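\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prob}[theo]{Problem}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\at}{\operatorname{at}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\begin{document}

\title[Free complements of maximal amenable MASAs]{Radial type MASAs are freely complemented, but not all maximal amenable MASAs are}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $x_1,x_2$ be self-adjoint elements of diffuse tracial von Neumann algebras $M_1,M_2$, and suppose that the masses of their largest atoms add up to less than one.
We prove that the subalgebra generated by $x_1+x_2$ is freely complemented in $M_1*M_2$, and that its position is unique up to automorphisms.
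In particular, the radial MASA of a free group factor and the maximal amenable MASAs constructed by Shimada are conjugate to the generator MASA.
We also construct a maximal amenable MASA of a free group factor which is not freely complemented.
This answers a question of Popa in the negative.
\end{abstract}

\maketitle

\section{Introduction}
The theory of maximal amenable subalgebras begins with Popa's theorem \cite{P} on the generator MASA of a free group factor.
What makes this example work is that it is \emph{freely complemented}: the ambient factor is the free product of the MASA and another subalgebra.
Every diffuse amenable subalgebra in such a position is maximal amenable, and it even contains each amenable subalgebra which it meets diffusely (see Boutonnet--Houdayer \cite{BH}).

Later examples came without any visible free complement.
The best known is the radial MASA of $L(\F_n)$, generated by $\sum_j(u_j+u_j^{-1})$, where the $u_j$ are the free generators.
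Cameron--Fang--Ravichandran--White \cite{CFRW} proved that it is maximal amenable, and asked whether an automorphism carries it onto the generator MASA.
Shimada \cite{Sh} considered two hyperfinite $\mathrm{II}_1$ factors $R_j$ and Haar unitaries $w_j$ generating Cartan subalgebras of them.
He proved that $w_1+w_1^{-1}+w_2+w_2^{-1}$ generates a maximal amenable subalgebra of $R_1*R_2\cong L(\F_2)$, and asked whether these subalgebras are conjugate to one another or to the generator MASA.
Boutonnet--Popa \cite{BP} obtained maximal amenability for weighted sums of semicircular elements taken from arbitrary free components.

All these subalgebras are test cases for a question of Popa: is every maximal amenable subalgebra of a free group factor freely complemented (see \cite{BP,BDH})?
Free complements have been found for certain perturbations of a generator by Jekel \cite{J}, and for MASAs assembled from corners of generator MASAs by Boschert--Davis--Hiatt \cite{BDH}, who also found a Haar unitary free from the radial MASA.
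The closest earlier result is due to Shlyakhtenko \cite{S3}, who showed that the commutator of the two generators of $\F_2$ generates a freely complemented MASA.
Soon afterwards OpenAI \cite{OAI} proved that all free group factors are isomorphic, and Shlyakhtenko \cite{S4} recast both arguments in terms of an approximation property for inclusions.
To our knowledge, the radial type examples and Popa's question have remained open.

Here we settle both.
We show that $x_1+x_2$ generates a freely complemented subalgebra of $M_1*M_2$ under a mild condition on atoms, with no Cartan, amenability or distributional assumption.
All the radial type examples above are therefore freely complemented, and those lying in a free group factor are conjugate to the generator MASA.
The natural final statement would be that every maximal amenable MASA of a free group factor behaves in this way.
We show that this is false.

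Two difficulties arise in the positive result.
First, the proof of \cite{S3} starts from explicit automorphisms fixing the commutator, and we need a substitute for them.
We construct flows on $M_1*M_2*L(\mathbf Z)$ which fix $x=x_1+x_2$ exactly.
They are of the type introduced by Voiculescu \cite{V2} and Shlyakhtenko \cite{S2}, except that their coefficients are infinite series, coming from a spectral gap.
Second, we have no candidate for the free complement.
Instead of looking for one, we show that the fine spectral structure of $x$ can be rotated by a new free unitary at little cost, and that any two MASAs with this property are conjugate.
To remove the auxiliary copy of $L(\mathbf Z)$ we use the main idea of \cite{OAI}, that a small perturbation of the generators can move a long word far.
Our addition is that this can be done while fixing $x$.

The counterexample is the algebra of an end stabilizer in a ray of finite Heisenberg groups.
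It was suggested by Ornstein's factor of a Bernoulli shift which does not split off \cite{Or}, but the proof uses no ergodic theory.

The results are stated in Section 2.
Section 3 contains the conjugacy criterion, and Section 4 the construction of the flows.
In Section 5 we absorb a free generator, and in Section 6 we verify the criterion.
Section 7 contains the counterexample.

\section{Main theorems}
Our von Neumann algebras have separable predual and carry a fixed faithful normal tracial state $\tau$.
Embeddings and isomorphisms are unital, normal and trace-preserving.
Density and pointwise convergence refer to $\|\cdot\|_2$.
For a self-adjoint element $y$, let $\at(y)$ be the largest mass of an atom of its distribution, with $\at(y)=0$ if there is no atom.

\begin{theo}\label{main}
Let $M_1,M_2$ be diffuse, and let $x_j\in M_j$ be self-adjoint elements with
\[ \at(x_1)+\at(x_2)<1. \]
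Set $M:=M_1*M_2$ and $B:=W^*(x_1+x_2)$.

\textup{(1)} We have $M=B*P$ for a subalgebra $P$ isomorphic to $M$.

\textup{(2)} If $\tilde B\subset\tilde M$ is another inclusion of this form and $M\cong\tilde M$, then some isomorphism $M\to\tilde M$ maps $B$ onto $\tilde B$.
\end{theo}

The hypothesis holds, for instance, if $x_1$ has no atoms and $x_2$ is not a scalar.
Sums of more than two terms are covered by grouping the terms, so the theorem also applies to the MASAs of \cite{BP}.

\begin{cor}
For $2\leq n<\infty$, an automorphism of $L(\F_n)$ maps the radial MASA onto the generator MASA.
For any Haar unitaries $w_j\in R_j$, an isomorphism $R_1*R_2\to L(\F_2)$ maps $W^*(w_1+w_1^{-1}+w_2+w_2^{-1})$ onto the generator MASA.
\end{cor}
\begin{proof}
These subalgebras have the form considered in Theorem \ref{main}, and $R_1*R_2\cong L(\F_2)$ by \cite{D}.
The generator MASA has this form as well.
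Indeed, if $s_1,\dots,s_n$ is a generating free semicircular system, then so is $(s_1+s_2)/\sqrt2,\ (s_1-s_2)/\sqrt2,\ s_3,\dots,s_n$.
Now apply statement (2).
\end{proof}

We will use the absorption theorem \cite{BH} in the following form: an amenable subalgebra of $N_1*N_2$ whose intersection with $N_1$ is diffuse lies in $N_1$.
Together with Theorem \ref{main} for the diffuse algebras $M_j*L(\mathbf Z)$, it gives the next corollary.

\begin{cor}
Let $M_1,M_2$ be not necessarily diffuse, and let $x_j\in M_j$ be self-adjoint with $\at(x_1)+\at(x_2)<1$.
Then $W^*(x_1+x_2)$ is maximal amenable in $M_1*M_2$, and it contains every amenable subalgebra with which it has diffuse intersection.
\end{cor}

Our second theorem shows that free complementation is not a consequence of maximal amenability.

\begin{theo}\label{counter}
For $2\leq n\leq\infty$, the factor $L(\F_n)$ contains a maximal amenable MASA which is not freely complemented.
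In particular, this MASA is not conjugate to the generator MASA.
\end{theo}

The constant $1$ in Theorem \ref{main} is sharp.
If $\at(x_1)+\at(x_2)>1$, then $x_1+x_2$ has an eigenvalue, so $B$ is not even a MASA.
Two projections of trace $1/2$ give equality, and they generate an amenable algebra strictly larger than $B$.
We do not decide the remaining boundary cases.

\begin{prob}
Suppose that $\at(x_1)+\at(x_2)=1$, that neither $x_j$ is a scalar, and that one of them has at least three spectral values.
Is $B$ freely complemented?
\end{prob}

\section{Renewable embeddings}
The aim of this section is a criterion for free complementation (Proposition \ref{criterion}).
The letter $S$ always denotes a standard semicircular element, and we write $N[S]:=N*W^*(S)$.

Set $A:=L^\infty[0,1]$, and let $A_n$ be the subalgebra spanned by the dyadic intervals of length $\eta:=2^{-n}$.
Let $\iota$ be an embedding of $A$ into a $\mathrm{II}_1$ factor $N$, and let $e_1,\dots,e_{2^n}$ be the minimal projections of $D:=\iota(A_n)$.
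Set
\[ H:=\eta^{-1/2}\sum_\nu e_\nu Se_\nu\in D'\cap N[S]. \]
A Haar unitary which generates $W^*(H)$ is said to be \emph{fresh} for $(\iota,n)$.

\begin{lemm}\label{fresh}
The element $H$ is standard semicircular.
If $W,\tilde W$ are fresh and $V\in D'\cap N$ is a unitary, then some automorphism of $N[S]$ fixes $N$ pointwise and maps $W$ to $\tilde WV$.
\end{lemm}
\begin{proof}
The elements $H$ and $S_0:=S-\eta^{1/2}H$ form an $N$-valued semicircular system in the sense of \cite{S1}.
For $y\in N$ we have $E_N(HyH)=E_D(y)$ and $E_N(HyS_0)=0$.
Hence $H$ and $S_0$ are free over $N$, the element $H$ is standard semicircular, and
\[ N[S]=\tilde N*_D\bigl(D\otimes W^*(H)\bigr),\qquad \tilde N:=W^*(N,S_0). \]
The automorphism of $W^*(H)$ taking $W$ to $\tilde W$ extends to this free product, so we may assume $\tilde W=W$.

The trace is determined by its restriction to $\tilde N$ and by its vanishing on the words $y_0W^{s_1}y_1\cdots W^{s_m}y_m$, where $m\geq1$, $s_l=\pm1$, $y_l\in\tilde N$, and $E_D(y_l)=0$ whenever $s_l=-s_{l+1}$.
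Since $E_D(VyV^*)=E_D(y)$, the substitution $W\mapsto WV$ preserves this class of words.
Thus it defines an endomorphism fixing $\tilde N$, and its inverse is given by $V^*$.
\end{proof}

\begin{lemm}\label{haar}
For any $\epsilon>0$, there are $t>0$ and a Haar unitary $C$ generating $W^*(S)$ with $\|e^{itS}-C\|_2<\epsilon$.
\end{lemm}
\begin{proof}
By the Riemann--Lebesgue lemma, the distribution of $e^{itS}$ tends to the Haar measure as $t\to\infty$.
Cut the circle into $m$ equal arcs, with $m$ large.
For large $t$, the corresponding spectral projections of $e^{itS}$ are close to a partition of unity $(p_l)$ in $W^*(S)$ with $\tau(p_l)=1/m$.
Choose $C$ so that $Cp_l$ generates $W^*(S)p_l$ and is uniformly distributed on the $l$-th arc.
\end{proof}

\begin{defi}
An embedding $\iota:A\to N$ is \emph{renewable} if the following holds for every finite set $F\subset N$, every $\epsilon>0$ and all sufficiently large $n$.
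There are an isomorphism $\Psi:N\to N[S]$ and a fresh unitary $W$ for $(\iota,n)$ such that
\[ \Psi\circ\iota=\Ad W\circ\iota,\qquad \|\Psi(y)-y\|_2<\epsilon\quad(y\in F). \]
\end{defi}

This property is invariant under isomorphisms of $N$.
We will use the following form of Elliott's intertwining argument; compare \cite[Section 1]{S4}.

\begin{lemm}\label{elliott}
Let $\Theta_k:N\to\tilde N$ \textup{(}$k\geq0$\textup{)} be embeddings, and let $Y_0\subset Y_1\subset\cdots$ be finite subsets of $N$ with dense union.
Assume that
\[ \sum_k\max_{y\in Y_k}\|\Theta_{k+1}(y)-\Theta_k(y)\|_2<\infty \]
and that $\operatorname{dist}(z,\Theta_k(Y_k))\to0$ for all $z$ in a dense subset of $\tilde N$.
Then $\Theta_k$ converges pointwise to an isomorphism $N\to\tilde N$.
\end{lemm}
\begin{proof}
The maps $\Theta_k$ are $L^2$-isometries which converge on a dense set, so they converge to an embedding $\Theta$.
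We have $\max_{y\in Y_k}\|\Theta(y)-\Theta_k(y)\|_2\to0$.
Hence the range of $\Theta$ is a dense von Neumann subalgebra, that is, all of $\tilde N$.
\end{proof}

\begin{prop}\label{criterion}
Let $\iota:A\to N$ be renewable.

\textup{(1)} For any renewable $\kappa:A\to N$, there is an automorphism $\theta$ of $N$ with $\theta\iota=\kappa$.

\textup{(2)} We have $N\cong N*L(\F_\infty)$.

\textup{(3)} We have $N=\iota(A)*P$ for a subalgebra $P\cong N$.
\end{prop}
\begin{proof}
Set $N_0:=N$ and $N_k:=N_{k-1}[S_k]$.
These algebras generate $N_\infty=N*L(\F_\infty)$.
Fix a dense sequence $(z_k)$ in $N_\infty$ with $z_k\in N_k$.

We construct isomorphisms $\Theta_k:N\to N_k$, starting with $\Theta_0=\id$, and write $\iota_k:=\Theta_k\iota$.
Given $\Theta_{k-1}$, choose a finite set $Y_{k-1}\subset N$ containing the previous sets, the first $k$ terms of a fixed dense sequence of $N$, and $\Theta_{k-1}^{-1}(z_j)$ for $j<k$.
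The embedding $\iota_{k-1}$ is renewable.
So for any sufficiently large $n_k>n_{k-1}$, we get a fresh unitary $W_k$ for $(\iota_{k-1},n_k)$ and an isomorphism $\Psi_k:N_{k-1}\to N_k$ which moves $\Theta_{k-1}(Y_{k-1})$ by less than $2^{-k}$.
Set $\Theta_k:=\Psi_k\Theta_{k-1}$.
Then
\[ \iota_k=\Ad W_k\circ\iota_{k-1}, \]
and in particular $\iota_k=\iota_{k-1}$ on $A_{n_k}$.
By Lemma \ref{elliott}, $\Theta_k$ converges to an isomorphism $\Theta:N\to N_\infty$, and $\Theta\iota=\iota_k$ on $A_{n_{k+1}}$.
This proves (2).

To prove (1), carry out the construction simultaneously for $\kappa$, with the same integers $n_k$.
Denote the resulting objects by $\tilde\Theta$, $\kappa_k$ and $\tilde W_k$.

\bigskip

\textbf{Claim.}
There are automorphisms $\rho_k$ of $N_k$, each extending the previous one, with $\rho_k\iota_k=\kappa_k$ on $A_{n_{k+1}}$.

\textit{Proof of Claim.}
Two embeddings of a finite dimensional algebra into a $\mathrm{II}_1$ factor are unitarily conjugate.
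This gives $\rho_0$.
Given $\rho_{k-1}$, it also gives a unitary $V\in N_{k-1}$ with $\Ad V\circ\rho_{k-1}\iota_{k-1}=\kappa_{k-1}$ on $A_{n_{k+1}}$.
Since $\rho_{k-1}\iota_{k-1}=\kappa_{k-1}$ on $A_{n_k}$, the unitary $V$ commutes with $\kappa_{k-1}(A_{n_k})$.
For the same reason, the extension of $\rho_{k-1}$ which fixes $S_k$ takes $W_k$ to a fresh unitary for $(\kappa_{k-1},n_k)$.
By Lemma \ref{fresh}, there is then an extension $\rho_k$ of $\rho_{k-1}$ with $\rho_k(W_k)=\tilde W_kV$.
On $A_{n_{k+1}}$ we get $\rho_k\iota_k=\Ad(\tilde W_kV)\circ\rho_{k-1}\iota_{k-1}=\kappa_k$.
\qed

\bigskip

The maps $\rho_k$ define an automorphism $\rho$ of $N_\infty$, and $\theta:=\tilde\Theta^{-1}\rho\Theta$ satisfies (1).

Finally, set $P:=N_\infty$.
By (2) we have $P\cong N$ and $A*P\cong N$.
By (1), statement (3) follows once the canonical embedding $A\to A*P$ is shown to be renewable.
By approximation we may assume that $F$ lies in the algebra generated by $A_m$ and $N_m$ for some $m$.
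Relabelling the generators $S_j$ with $j>m$ gives an isomorphism $\Phi:A*P\to A[S]*P$ which fixes $A*N_m$.
For $n\geq m$, a fresh unitary $W$ lies in $A[S]$ and commutes with $A_m$.
Hence $\Psi:=(\Ad W*\id_P)\circ\Phi$ fixes $F$ and agrees with $\Ad W$ on $A$.
\end{proof}

\section{Flows fixing a self-adjoint element}
From here until the end of Section 6, the algebras $M_1,M_2$ are diffuse and $M=M_1*M_2$.
Thus $M$ is a $\mathrm{II}_1$ factor.
In this section we produce many automorphisms of $M[S]$ which fix $x_1+x_2$.

\subsection{Derivations}
Let $\cA$ be the $*$-algebra generated by $M_1$ and $M_2$.
A \emph{reduced word of length $d$} is a product of $d$ centered elements taken alternately from $M_1$ and $M_2$; the word of length $0$ is $1$.
Set $\cT:=\cA\otimes\cA^{\mathrm{op}}$, with the norms $\|\cdot\|$ and $\|\cdot\|_p$ of $M\bar\otimes M^{\mathrm{op}}$.
Let $\cT_r$ be the span of the tensors $a\otimes b$ of reduced words whose lengths add up to at most $r$.

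We write $(a\otimes b)\#z:=azb$.
By freeness $\|h\#S\|_2=\|h\|_2$, so $h\#S\in L^2(M[S])$ is defined for every $h\in M\bar\otimes M^{\mathrm{op}}$.
Call $h$ \emph{real} if it is fixed by the conjugate-linear map $(a\otimes b)^\dagger:=b^*\otimes a^*$.
The real elements form a $*$-algebra over $\mathbf R$.

For $j=1,2$, define Voiculescu's liberation derivation \cite{V1}, $\partial_j:\cA\to\cT$, by
\[ \partial_jy=i(1\otimes y-y\otimes1)\quad(y\in M_j),\qquad \partial_j|_{M_{3-j}}=0, \]
and by the rule $\partial_j(yz)=(1\otimes z)\partial_jy+(y\otimes1)\partial_jz$.
For a pair $g=(g_1,g_2)$ in $M\bar\otimes M^{\mathrm{op}}$, set
\[ \partial_gy:=\partial_1(y)g_1+\partial_2(y)g_2. \]
Thus $\partial_g(y)\#S=i[g_j\#S,y]$ for $y\in M_j$, and $\partial_g(y^*)=(\partial_gy)^\dagger$ if $g$ is real.
The norm of a pair is the sum of the norms of its entries.

For a reduced word we have
\begin{equation}\label{cut}
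\partial_j(y_1\cdots y_d)=\sum_{l=0}^d c_l\; y_1\cdots y_l\otimes y_{l+1}\cdots y_d,
\end{equation}
where $c_l\in\{0,\pm i\}$ depends only on the algebras to which the letters belong.
Hence $\partial_j$ preserves the total length, and
\begin{equation}\label{sqrt}
\|\partial_jy\|_2\leq\|(1+\ell)^{1/2}y\|_2\qquad(y\in\cA),
\end{equation}
where $\ell$ is the operator on $L^2(M)$ which multiplies a reduced word by its length.

Let $a,b$ be reduced words.
By (\ref{cut}), the functional $y\mapsto(\tau\otimes\tau)(\partial_j(y)(a\otimes b))$ is a multiple of $y\mapsto\tau(bay)$ if the concatenation $ba$ is reduced, and is zero otherwise.
So for $g\in\cT_r^2$ there is a unique $\beta(g)\in\cA$ with
\begin{equation}\label{beta}
\tau(\beta(g)y)=(\tau\otimes\tau)(\partial_gy)\qquad(y\in\cA).
\end{equation}
It is centered, and it is self-adjoint if $g$ is real.
It involves only words of length at most $r$, so (\ref{sqrt}) gives
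\begin{equation}\label{betabound}
\|\beta(g)\|_2\leq\sqrt{r+1}\,\|g\|_2.
\end{equation}
We record two special cases.
For a reduced word $\gamma$ and for $k\in\cT$,
\begin{equation}\label{special}
\beta(\gamma\otimes\gamma^*,0)=0,\qquad \beta(k,k)=i(\tau\otimes\id-\id\otimes\tau)(k).
\end{equation}
The first holds because $\gamma^*\gamma$ is not reduced unless $\gamma=1$.
The second holds because $\partial_1y+\partial_2y=i(1\otimes y-y\otimes1)$ for all $y\in\cA$.

\subsection{Exponentiation}
Call a pair $g$ \emph{admissible} if $g=\sum_{r\geq0}g^{(r)}$, where $g^{(r)}\in\cT_r^2$ is real and $\|g^{(r)}\|$ decays exponentially.
By (\ref{betabound}), the series $\beta(g):=\sum_r\beta(g^{(r)})$ converges in $L^2(M)$, and (\ref{beta}) still holds.

\begin{prop}\label{flow}
For any admissible $g$, there is a one-parameter group $(\alpha_t)$ of automorphisms of $M[S]$ such that, in $L^2(M[S])$,
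\[ \frac d{dt}\alpha_t(y)=\alpha_t(\partial_g(y)\#S)\quad(y\in\cA),\qquad \frac d{dt}\alpha_t(S)=-\alpha_t(\beta(g)). \]
\end{prop}
\begin{proof}
Let $\cC$ be the $*$-algebra generated by $\cA$ and $S$.
Define a $*$-derivation $\delta_g:\cC\to L^2(M[S])$ by $\delta_gy=\partial_g(y)\#S$ for $y\in\cA$ and $\delta_gS=-\beta(g)$.
The first claim below is the construction of \cite{V2,S2}, which we repeat in our setting.

\bigskip

\textbf{Claim 1.}
If $g\in\cT^2$ is real, then $\tau\circ\delta_g=0$ and the proposition holds for $g$.

\textit{Proof of Claim 1.}
The functional $\tau\circ\delta_g$ vanishes on commutators.
It vanishes on $\cA$ and on $\mathbf C[S]$ because $S$ and $\beta(g)$ are centered.
It remains to consider $a_1z_1\cdots a_pz_p$ with centered $a_l\in\cA$ and $z_l\in\mathbf C[S]$.

Expand $\delta_g(a_l)$ into alternating products of centered letters from $\cA$ and $\mathbf C[S]$.
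Each product has exactly one letter from $\mathbf C[S]$.
In the same way, each product in $\delta_g(z_l)$ has exactly one letter from $\cA$.
By freeness, all terms in the Leibniz expansion of $\delta_g(a_1z_1\cdots a_pz_p)$ have trace zero if $p\geq2$.
For $p=1$, let $\partial_S$ be the difference quotient.
Since $\tau(Sz)=(\tau\otimes\tau)(\partial_Sz)$, we get
\[ \tau(\delta_g(az))=(\tau\otimes\tau)(\partial_ga)\,\tau(Sz)-\tau(\beta(g)a)\,(\tau\otimes\tau)(\partial_Sz)=0. \]

Now call the contractions in $M_1\cup M_2\cup\{S/2\}$ letters.
There are $c,m\geq1$ such that $\delta_g$ maps each letter to a combination of products of at most $m+1$ letters, with coefficients of total modulus at most $c$.
So a product $y$ of $d$ letters satisfies
\[ \|\delta_g^ky\|\leq c^k\,d(d+m)\cdots(d+(k-1)m). \]
Hence $\alpha_t:=\sum_kt^k\delta_g^k/k!$ converges in norm on $\cC$ for $|t|<1/(cm)$.
It is a trace-preserving $*$-homomorphism, so it extends to $M[S]$.
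The same estimate gives $\alpha_s\alpha_t=\alpha_{s+t}$ for small $s,t$.
Thus these maps extend to a one-parameter group of automorphisms.
\qed

\bigskip

For admissible $g$, the series $\sum_r\delta_{g^{(r)}}$ converges pointwise on $\cC$ to $\delta_g$.
By Claim 1, $\delta_g$ is skew-symmetric.

\bigskip

\textbf{Claim 2.}
The operator $\delta_g$ is essentially skew-adjoint on $\cC$.

\textit{Proof of Claim 2.}
We use the Fock space decomposition \cite{S1}
\[ L^2(M[S])=\bigoplus_{p\geq0}L^2(M)^{\otimes(p+1)}. \]
Here $\cC$ is the algebraic direct sum of the algebraic tensor powers of $\cA$, and $a_0Sa_1\cdots Sa_p$ equals $a_0\otimes\cdots\otimes a_p$ plus tensors with at most $p-1$ factors.
Let $\cN$ act on the $p$-th summand as $\sum_{l=0}^p(1+\ell_l)$, where $\ell_l$ is $\ell$ acting on the $l$-th factor.
Then $\cC$ is a core for $\cN$.

Let $f\in\cT_r^2$ be real, and set
\[ J(a_0\otimes\cdots\otimes a_p):=\sum_{l=0}^pa_0\otimes\cdots\otimes\partial_fa_l\otimes\cdots\otimes a_p. \]
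By the Leibniz rule, $\delta_f-J$ maps tensors with $p+1$ factors to tensors with at most $p$ factors.
Skew-symmetry then forces
\[ \langle\delta_f\xi,\xi'\rangle=\langle J\xi,\xi'\rangle-\langle\xi,J\xi'\rangle\qquad(\xi,\xi'\in\cC). \]
If $\xi$ lies in the $p$-th summand and $\cN\xi=d\xi$, then (\ref{sqrt}) and the Cauchy--Schwarz inequality give
\[ \|J\xi\|_2\leq\|f\|\sum_l\|(1+\ell_l)^{1/2}\xi\|_2\leq\|f\|\sqrt{(p+1)d}\,\|\xi\|_2\leq d\,\|f\|\,\|\xi\|_2. \]
Different values of $p$ give orthogonal images, and $J$ changes the eigenvalue of $\cN$ by at most $r+1$.

Apply this to $f=g^{(r)}$ and sum over $r$.
We obtain $c>0$ and $\rho<1$ such that
\[ |\langle\delta_g\xi,\xi'\rangle|\leq c\,\rho^{|d-d'|}\min(d,d')\,\|\xi\|_2\|\xi'\|_2 \]
whenever $\xi,\xi'\in\cC$ are eigenvectors of $\cN$ with eigenvalues $d,d'$.
The Schur test yields a constant $c'$ such that, for all $\xi\in\cC$,
\[ \|\delta_g\xi\|_2\leq c'\|\cN\xi\|_2,\qquad |\langle\delta_g\xi,\cN\xi\rangle+\langle\cN\xi,\delta_g\xi\rangle|\leq c'\|\cN^{1/2}\xi\|_2^2. \]
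These are the hypotheses of Nelson's commutator theorem \cite[Theorem X.37]{RS} for $i\delta_g$, and its conclusion is the claim.
\qed

\bigskip

Claim 2 also applies to the partial sums of $g$.
So $\cC$ is a common core for the generators, and they converge on it.
By \cite[Theorems VIII.25 and VIII.21]{RS}, the flows of the partial sums converge strongly on $L^2(M[S])$ to the unitary group generated by $\delta_g$.
A pointwise limit of automorphisms is an endomorphism, and the limits at $t$ and $-t$ are mutually inverse.
This completes the proof.
\end{proof}

\subsection{Regular elements}
Call a self-adjoint element $x\in\cA$ \emph{regular} if its distribution has no atoms and
\[ \Delta:=\partial_1(x)\partial_1(x)^*+\partial_2(x)\partial_2(x)^* \]
is invertible in $M\bar\otimes M^{\mathrm{op}}$.

\begin{lemm}\label{regular}
If $\at(x_1)+\at(x_2)<1$, then $x=x_1+x_2$ is regular.
\end{lemm}
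\begin{proof}
By Bercovici--Voiculescu \cite{BV}, an atom of $x$ requires atoms of $x_1$ and $x_2$ whose masses add up to more than $1$.
So $x$ has none.

Represent $M\bar\otimes M^{\mathrm{op}}$ on the Hilbert--Schmidt operators on $L^2(M)$.
If $\Delta=\sum_j(1\otimes x_j-x_j\otimes1)^2$ is not invertible, there are Hilbert--Schmidt operators $\xi_k$ of norm one with $\|[x_j,\xi_k]\|_{\mathrm{HS}}\to0$ for $j=1,2$.
A weak$^*$ limit point $\varphi$ of the states $\operatorname{Tr}(\xi_k^*\,\cdot\,\xi_k)$ on $\mathbf B(L^2(M))$ is invariant under every $\Ad e^{itx_j}$.

Let $p_j$ be the projection onto the closed span of the reduced words which do not begin with a letter from $M_j$.
As a left $M_j$-module, $L^2(M)=L^2(M_j)\otimes p_jL^2(M)$.
In this picture $p_j=p\otimes1$, where $p$ is the projection onto $\mathbf C1$.
By the mean ergodic theorem, the time averages of $e^{itx_j}pe^{-itx_j}$ converge in Hilbert--Schmidt norm to $\sum_\lambda f_\lambda pf_\lambda$, where $f_\lambda$ runs over the eigenprojections of $x_j$.
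This limit has operator norm $\at(x_j)$.
Hence $\varphi(p_j)\leq\at(x_j)$, which contradicts $p_1+p_2\geq1$.
\end{proof}

Until the end of Section 6, we fix a regular element $x$ and set $B:=W^*(x)$.
Define
\[ X:=i(1\otimes x-x\otimes1)=\partial_1x+\partial_2x,\qquad v:=\bigl(\partial_1(x)^*\Delta^{-1},\ \partial_2(x)^*\Delta^{-1}\bigr). \]
The Neumann series for $\Delta^{-1}$ shows that $v$ is admissible.
So is $vh:=(v_1h,v_2h)$ for every real $h\in\cT$.
We have $\partial_vx=1\otimes1$.
Hence for every real pair $f\in\cT^2$, the pair
\begin{equation}\label{vertical}
g:=f-v\,\partial_f(x)
\end{equation}
is admissible and satisfies $\partial_gx=0$.
Its flow therefore fixes $B$ pointwise.
Set $\zeta:=\beta(v)\in L^2(M)$.

\begin{lemm}\label{horizontal}
Let $h\in\cT_r$ be real.

\textup{(1)} We have $\|\beta(vh)\|_2\leq c_0\sqrt{r+1}\,\|h\|_2$, where $c_0$ depends only on $x$.

\textup{(2)} If $h$ is a polynomial in $x\otimes1$ and $1\otimes x$ which changes sign under the flip $a\otimes b\mapsto b\otimes a$, then $\beta(vh)=-h\#\zeta$.
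\end{lemm}
\begin{proof}
(1) Apply (\ref{betabound}) to each $v^{(s)}h\in\cT_{r+s}^2$ and sum over $s$.

(2) On polynomials in $x$, the derivation $\partial_v$ is the difference quotient.
For such a polynomial $p$, set $p^\flat:=(\tau\otimes\id)(\partial_vp)=(\id\otimes\tau)(\partial_vp)\in B$.
Let $q$ be another polynomial in $x$ and let $y\in\cA$.
Expanding $\partial_v(pyq)$ by the Leibniz rule and using (\ref{beta}), we get
\[ (\tau\otimes\tau)\bigl(\partial_v(y)(p\otimes q)\bigr)=\tau\bigl((q\zeta p-qp^\flat-q^\flat p)y\bigr). \]
The term $qp^\flat+q^\flat p$ is symmetric in $p$ and $q$, so it contributes nothing for $h$.
\end{proof}

\section{Absorbing a free generator}
Our goal in this section is the following version, relative to $B$, of the isomorphism theorem of \cite{OAI}.

\begin{prop}\label{absorb}
For any finite set $F\subset M$ and any $\epsilon>0$, there is an isomorphism $\Phi:M\to M[S]$ which fixes $B$ pointwise and satisfies $\|\Phi(y)-y\|_2<\epsilon$ for $y\in F$.
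\end{prop}

Take Haar unitaries $a\in M_1$ and $b\in M_2$.
They generate a free group $\Gamma$, whose elements are reduced words.
For an integer $L\geq2$, set
\[ p_0:=1,\qquad p_l:=ab^Lab^{L^2}\cdots ab^{L^l},\qquad w_L:=p_L,\qquad R_L:=\sum_{l=0}^{L-1}p_l. \]
The next lemma is a variant of the small cocycle lemma of \cite{OAI}, and we follow its proof.
The additional point that we need is the linear bound on lengths.

\begin{lemm}\label{cocycle}
For any $\epsilon>0$, there are a constant $c$ and elements $\xi_L\in\mathbf R\Gamma$ satisfying the following conditions for all large $L$.

\textup{(1)} We have $\|R_L(1-a)\xi_L-1\|_2<\epsilon$.

\textup{(2)} We have $\|R_L\|_6\leq cL^{1/2}$ and $\|\xi_L\|_6\leq cL^{-1/2}$.

\textup{(3)} The element $\xi_L$ is a combination of reduced words of length at most $cL$.
\end{lemm}
\begin{proof}
The moment $\tau((R_LR_L^*)^k)$ counts the solutions of
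\[ p_{l_1}p_{l_2}^{-1}\cdots p_{l_{2k-1}}p_{l_{2k}}^{-1}=1. \]
For $L>2k$, the total exponent of $b$ shows that in a solution each index occurs equally often in odd and in even positions.
Discarding $O(L^{k-1})$ tuples, we may assume that there are exactly $k$ distinct indices $m_1<\dots<m_k$, and that $m_j-m_{j-1}\geq2$, where $m_0:=0$.

The elements $p_{m_{j-1}}^{-1}p_{m_j}$ are then free generators of a subgroup.
Indeed, they involve disjoint sets of exponents of $b$, so in a reduced product of them and their inverses, the second letter $a$ of each factor survives.
Hence $p_{m_1},\dots,p_{m_k}$ are free as well, and the tuple is a solution exactly when its pairing is non-crossing.
Thus $L^{-k}\tau((R_LR_L^*)^k)$ tends to the $k$-th Catalan number.
In other words, $R_LR_L^*/L$ converges in moments to the free Poisson law $\mu$ on $[0,4]$, which has no atom at $0$.

Choose a real polynomial $q$ with $\|1-tq(t)\|_{L^2(\mu)}<\epsilon/2$, and set
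\[ \xi_L':=L^{-1}R_L^*\,q(R_LR_L^*/L). \]
For large $L$ we have $\|R_L\xi_L'-1\|_2<\epsilon/2$.
By the convergence of moments, $L^{-1/2}\|R_L\|_6$ and $L^{1/2}\|\xi_L'\|_6$ are bounded.
Set $\chi:=m^{-1}\sum_{j=0}^{m-1}a^j$.
Since $\|\chi\|_6\to0$ as $m\to\infty$, H\"older's inequality lets us fix $m$ with $\|R_L\chi\xi_L'\|_2<\epsilon/2$ for all $L$.
Write $1-\chi=(1-a)\xi''$, where $\xi''$ is a real polynomial in $a$.
Then $\xi_L:=\xi''\xi_L'$ satisfies (1) and (2).
It satisfies (3) because each $p_l$ has length at most $2L$.
\end{proof}

The derivation suggested by this lemma moves $x$.
We correct it by an inner derivation, whose effect on $w_L$ is small.
What remains is concentrated near the diagonal of the joint spectrum of $x\otimes1$ and $1\otimes x$, and is removed by (\ref{vertical}).

\begin{lemm}\label{amplify}
For any $\epsilon>0$, there are a unitary $w\in\cA$ and an admissible pair $g$ with $\partial_gx=0$ such that
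\[ \|g\|_2<\epsilon,\qquad \|\beta(g)\|_2<\epsilon,\qquad \|\partial_gw-i(1\otimes w)\|_2<\epsilon. \]
\end{lemm}
\begin{proof}
Take $c$ and $\xi=\xi_L$ from Lemma \ref{cocycle} for $\epsilon/2$, and set $w:=w_L$.
The map $\sigma(\gamma):=\gamma\otimes\gamma^*$ extends to a trace-preserving $*$-homomorphism from $\mathbf R\Gamma$ into the real elements of $\cT$.
It preserves the $L^p$-norms.
The Leibniz rule gives
\[ \partial_1w=i(1\otimes w)\,\sigma(R_L(1-a)),\qquad \partial_1w+\partial_2w=i(1\otimes w-w\otimes1). \]
In particular, $\|\partial_jw\|_6\leq2cL^{1/2}+2$.

Set $\psi:=(1-\|X\|^{-2}X^*X)^m$.
Since $x$ has no atoms, $X$ is injective, so $\|\psi\|_6\to0$ as $m\to\infty$.
Since $X^*=-X$, we have $\psi=1-X\phi$, where $\phi$ is a polynomial in $X$ with real coefficients.
Define
\[ k:=\phi\,\partial_1(x)\sigma(\xi),\qquad f:=(\sigma(\xi)-k,\,-k),\qquad h:=\partial_fx=\psi\,\partial_1(x)\sigma(\xi), \]
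and let $g:=f-vh$, as in (\ref{vertical}).

Fix $m$ and let $L\to\infty$.
Then $\|k\|_2\to0$ and $\|f\|_2\to0$.
By H\"older's inequality,
\[ \|h\|_2\leq\|h\|_3\leq c\,\|\partial_1x\|\,\|\psi\|_6\,L^{-1/2}. \]
Hence $\|g\|_2\to0$.
By (\ref{special}), we have $\|\beta(f)\|_2\leq2\|k\|_2\to0$.
Since $h\in\cT_r$ with $r=2cL+O(1)$, Lemma \ref{horizontal} (1) gives
\[ \limsup_L\|\beta(g)\|_2\leq c_0\sqrt{2c}\;c\,\|\partial_1x\|\,\|\psi\|_6. \]
Finally, we have
\[ \partial_gw=i(1\otimes w)\sigma(R_L(1-a)\xi)-i(1\otimes w-w\otimes1)k-\sum_j\partial_j(w)v_jh. \]
Using $\|\partial_j(w)v_jh\|_2\leq\|\partial_jw\|_6\|v_j\|\|h\|_3$, we obtain
\[ \limsup_L\|\partial_gw-i(1\otimes w)\|_2\leq\epsilon/2+2c^2\|v\|\,\|\partial_1x\|\,\|\psi\|_6. \]
The constants in front of $\|\psi\|_6$ do not depend on $m$.
So it suffices to take first $m$ and then $L$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{absorb}]
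Fix a Haar unitary $C_0$ generating $W^*(S)$.
Let $F\subset\cA$ be finite and let $\epsilon>0$.
Take $t$ and $C$ from Lemma \ref{haar}.
Then take $w$ and $g$ from Lemma \ref{amplify} for a number $\epsilon'>0$, and let $(\alpha_s)$ be the flow of $g$.
It fixes $B$, and for $s\geq0$ and $y\in\cA$ we have
\[ \|\alpha_s(y)-y\|_2\leq s\epsilon'\max_j\|\partial_jy\|,\qquad \|\alpha_s(S)-S\|_2\leq s\epsilon'. \]
Moreover, $\|\partial_g(w)\#S-iSw\|_2<\epsilon'$.
So the derivative of $e^{-isS}\alpha_s(w)$ has $L^2$-norm at most $(1+s)\epsilon'$.
If $\epsilon'$ is small enough, then $\alpha_t$ moves $F$ by less than $\epsilon$, and $\|\alpha_t(w)-Cw\|_2<2\epsilon$.

The unitary $C_0w^*$ is Haar, is free from $M$, and generates $M[S]$ together with $M$.
So an automorphism $\pi$ of $M[S]$ fixes $M$ and maps $C$ to $C_0w^*$.
The automorphism $\theta:=\pi\alpha_t$ fixes $B$, moves $F$ by less than $\epsilon$, and satisfies $\|\theta(w)-C_0\|_2<2\epsilon$.

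The $*$-polynomials in $C_0$ with coefficients in $\cA$ are dense in $M[S]$, and we may substitute $w$ for $C_0$ in them.
This gives the following statement.
For any finite sets $Y\subset M$ and $Z\subset M[S]$ and any $\epsilon>0$, some automorphism $\theta$ of $M[S]$ fixes $B$, moves $Y$ by less than $\epsilon$, and satisfies $\operatorname{dist}(z,\theta(M))<\epsilon$ for $z\in Z$.

Now let $F$ and $\epsilon$ be as in the proposition, and let $(z_j)$ be dense in $M[S]$.
Start with $\Theta_0:=\id$ and $Y_0:=F$.
Apply the statement to $Y_k$, to $Z=\{\Theta_k^{-1}(z_j)\mid j\leq k\}$ and to $2^{-k-2}\epsilon$, obtaining $\theta_k$.
Set $\Theta_{k+1}:=\Theta_k\theta_k$.
Let $Y_{k+1}$ consist of $Y_k$, elements of $M$ realizing the approximation of $Z$, and the next term of a dense sequence of $M$.
By Lemma \ref{elliott}, $\Theta_k|_M$ converges to the required isomorphism.
\end{proof}

\section{The subalgebra is freely complemented}
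Let $\iota:A\to B$ be the isomorphism given by the distribution function of $x$.
The minimal projections $e_\nu$ of $\iota(A_n)$ are the spectral projections of $x$ for intervals $I_\nu$ which partition $[-\|x\|,\|x\|]$.
We use $\eta$ and $H$ as in Section 3.
The idea of the next proof is that conjugation by $e^{isH}$ changes $x$ very slowly, so that the correction (\ref{vertical}) is negligible.

\begin{prop}\label{rotate}
Let $F\subset M$ be finite and let $\epsilon>0$.
For all sufficiently large $n$, there are an automorphism $\alpha$ of $M[S]$ fixing $B$ pointwise and a fresh unitary $W$ for $(\iota,n)$ such that
\[ \|W\alpha(y)W^*-y\|_2<\epsilon\qquad(y\in F). \]
\end{prop}
\begin{proof}
We may assume that $F$ consists of contractions in $\cA$, and it suffices to obtain the bound $7\epsilon$.
By Lemmas \ref{fresh} and \ref{haar}, there is $t>0$ such that for every $n$ some fresh unitary $W$ satisfies $\|e^{itH}-W\|_2<\epsilon$.
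Fix $K>2\|x\|/\epsilon^2$.
Call $\nu$ good if $|I_\nu|\leq K\eta$.
At most $2\|x\|/(K\eta)$ indices are not good, so their projections have total trace less than $\epsilon^2$.
Set
\[ k_0:=\eta^{-1/2}\sum_{\nu\ \mathrm{good}}e_\nu\otimes e_\nu,\qquad H_0:=k_0\#S. \]
Then $\|k_0\|_2\leq1$ and $\|e^{itH_0}-W\|_2<3\epsilon$.

The relative commutants of $\iota(A_n)$ decrease to $B'\cap M$.
Hence
\[ \omega_n:=\Bigl\|\sum_\nu e_\nu\zeta e_\nu-E_{B'\cap M}(\zeta)\Bigr\|_2\longrightarrow0. \]
For good $\nu$ we have $\|X(e_\nu\otimes e_\nu)\|\leq K\eta$, and $\|[z,x]\|_2\leq K\eta\|z\|_2$ for $z\in e_\nu L^2(M)e_\nu$.
Also $E_{B'\cap M}(\zeta)$ commutes with $x$.
Therefore
\[ \|Xk_0\|_2\leq K\eta,\qquad \|(Xk_0)\#\zeta\|_2\leq K\eta^{1/2}\omega_n. \]

Approximate each $e_\nu$ boundedly and strongly by real polynomials $\phi_\nu(x)$.
In this way we find $k=\eta^{-1/2}\sum_{\nu\ \mathrm{good}}\phi_\nu(x)\otimes\phi_\nu(x)$ with
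\[ \|k-k_0\|_2\leq\eta,\qquad \|Xk\|_2\leq2K\eta,\qquad \|(Xk)\#\zeta\|_2\leq K\eta^{1/2}\omega_n+\eta. \]
Apply (\ref{vertical}) to $f=(-k,-k)$.
This gives $g=f+vXk$, whose flow $(\alpha_s)$ fixes $B$.

The flip fixes $k$ and changes the sign of $Xk$.
So $\beta(g)=-(Xk)\#\zeta$ by (\ref{special}) and Lemma \ref{horizontal} (2).
Since $\alpha_s$ fixes each $e_\nu$, we have for $s\geq0$
\[ \|\alpha_s(H_0)-H_0\|_2\leq\eta^{-1/2}\|\alpha_s(S)-S\|_2\leq s(K\omega_n+\eta^{1/2}). \]
For $y\in F$, set $r_y:=\partial_g(y)\#S+i[H_0,y]$.
Since $\partial_f(y)\#S=-i[k\#S,y]$, we have
\[ \|r_y\|_2\leq2\eta+2K\eta\|\partial_vy\|. \]
Now
\[ \frac d{ds}\Ad e^{isH_0}(\alpha_s(y))=\Ad e^{isH_0}\Bigl(i[H_0-\alpha_s(H_0),\alpha_s(y)]+\alpha_s(r_y)\Bigr). \]
Integrating, we obtain
\[ \|\Ad e^{itH_0}(\alpha_t(y))-y\|_2\leq t^2(K\omega_n+\eta^{1/2})+t\|r_y\|_2. \]
The numbers $t$ and $K$ do not depend on $n$, so the right hand side is less than $\epsilon$ for large $n$.
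Replacing $e^{itH_0}$ by $W$ costs at most $6\epsilon$.
Thus $\alpha:=\alpha_t$ works.
\end{proof}

\begin{theo}\label{general}
Let $M_1,M_2$ be diffuse, and let $x$ be any regular element of their algebraic free product.
Then $\iota$ is renewable.
In particular, $W^*(x)$ is freely complemented in $M_1*M_2$.
\end{theo}
\begin{proof}
Given $F$ and $\epsilon$, take $\Phi$ from Proposition \ref{absorb}, and for large $n$ take $\alpha$ and $W$ from Proposition \ref{rotate}.
The isomorphism $\Psi:=\Ad W\circ\alpha\circ\Phi$ agrees with $\Ad W$ on $B$ and moves $F$ by less than $2\epsilon$.
The last assertion is Proposition \ref{criterion} (3).
\end{proof}

Theorem \ref{main} now follows from Lemma \ref{regular}, Theorem \ref{general}, and statements (3) and (1) of Proposition \ref{criterion}.

\section{A maximal amenable MASA with no free complement}
It remains to prove Theorem \ref{counter}.
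We have $L(\F_n)\cong L(\F_\infty)$ by \cite{OAI}; this also follows from Theorem \ref{general} and Proposition \ref{criterion} (2).
So it is enough to treat $n=\infty$.
Apart from $N[S]$, the notation of the previous sections is no longer in force.

\subsection{The group}
Let $K_0\subset K_1\subset\cdots$ be finite fields with $|K_k|=2^{2^k}$.
For $k\geq1$, let $U_k$ be the Heisenberg group $K_{k-1}\times K_k\times K_k$ with the product
\[ (s,t,z)(s',t',z')=(s+s',\,t+t',\,z+z'+st'). \]
Denote its three coordinate subgroups by $X_k$, $Y_k$ and $Z_k$.
The last one is central.
Set
\[ \Lambda_k:=Y_1\times\cdots\times Y_k,\qquad G_k:=\Lambda_{k-1}\times U_k,\qquad E_k:=\Lambda_k\times Z_k\subset G_k, \]
where $\Lambda_0$ is trivial.
Embed $E_k$ into $G_{k+1}=\Lambda_k\times U_{k+1}$ by the identity on $\Lambda_k$ and the identification $Z_k=K_k=X_{k+1}$.
Define
\[ G:=G_1*_{E_1}G_2*_{E_2}G_3*_{E_3}\cdots,\qquad \Lambda:=\bigcup_k\Lambda_k. \]
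The group $\Lambda$ is infinite and abelian.
Set $N:=L(G)*L(\F_\infty)$ and $Q:=L(\Lambda)$.

\begin{lemm}
We have $N\cong L(\F_\infty)$.
\end{lemm}
\begin{proof}
Write $L(\F_\infty)$ as the free product of copies $L_1,L_2,\dots$ of itself.
Let $N_k$ be generated by $G_1,\dots,G_k$ and $L_1,\dots,L_k$.
Then
\[ N_{k+1}=N_k*_{L(E_k)}\bigl(L(G_{k+1})*L_{k+1}\bigr). \]
By Dykema \cite{D}, $D*L(\F_\infty)\cong L(\F_\infty)$ for every finite dimensional $D$.
Any two embeddings of $L(E_k)$ into this factor are unitarily conjugate.
Hence $L(G_{k+1})*L_{k+1}$ is isomorphic to $L(E_k)*L(\F_\infty)$ by a map fixing $L(E_k)$.
It follows that $N_{k+1}$ is the free product of $N_k$ and a copy of $L(\F_\infty)$.
Since $N_1\cong L(\F_\infty)$ and the $N_k$ generate $N$, the lemma follows.
\end{proof}

\begin{lemm}\label{maximal}
The subalgebra $Q$ is a maximal amenable MASA of $N$.
Moreover, $Z_k\cap\Lambda$ is trivial for every $k$.
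\end{lemm}
\begin{proof}
The Bass--Serre tree of $G$ is locally finite.
It contains a ray $v_1,v_2,\dots$, where $v_k$ has stabilizer $G_k$ and the edge $v_kv_{k+1}$ has stabilizer $E_k$.
Let $\omega$ be the end of this ray.
Inside $G_{k+1}$ we see that $E_k\cap E_{k+1}=\Lambda_k$.
Hence $\bigcap_{j\geq k}E_j=\Lambda_k$.
The vertices $v_k$ lie in distinct orbits, so an element fixing $\omega$ fixes a subray pointwise.
Thus the stabilizer of $\omega$ is $\Lambda$.
An element of $Z_k\cap\Lambda$ fixes the whole ray from $v_k$ on, so it lies in $Z_k\cap\Lambda_k$ and is trivial.

The group $\Lambda$ preserves the horocycle through $v_1$ centered at $\omega$.
For any other end $\omega'$, the line from $\omega'$ to $\omega$ meets this horocycle in exactly one vertex.
This defines a Borel $\Lambda$-equivariant map from the ends other than $\omega$ to a countable set.
All $\Lambda$-orbits in that set are infinite, because vertex stabilizers are finite.
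Hence the point mass at $\omega$ is the only $\Lambda$-invariant probability measure on the compact space of ends.

We now apply the criterion of Boutonnet--Carderi \cite{BC}.
It says that, for an amenable subgroup $\Lambda\subset G$, the algebra $L(\Lambda)$ is maximal amenable in $L(G)$ if $G$ acts continuously on a compact space in such a way that $g\mu\perp\mu$ for every $\Lambda$-invariant probability measure $\mu$ and every $g\notin\Lambda$.
So $Q$ is maximal amenable in $L(G)$, and by the absorption theorem also in $N$.
Being abelian, it is a MASA.
\end{proof}

\subsection{Propagation of invariant vectors}
In a unitary representation $\pi$ of $G$, let $P_k$ be the projection onto the $Z_k$-fixed vectors.
Set $\delta_l:=\sum_{j\geq l}|K_j|^{-1}$.
The first step of the next proof is the standard angle estimate for Heisenberg groups, as used by Ershov--Jaikin-Zapirain \cite{EJ}.

\begin{lemm}\label{propagate}
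Let $\xi$ be a $\Lambda$-fixed unit vector.
Then $P_k\xi$ converges in norm to a $\Lambda$-fixed vector $\xi_\infty$, and $\|\xi_\infty\|^2\geq\|P_l\xi\|^2-\delta_l$ for every $l\geq1$.
\end{lemm}
\begin{proof}
Let $j\geq2$, and let $\xi'$ be fixed by $Y_j$.
Decompose $\xi'=\sum_\chi\xi_\chi$ according to the characters of $Z_j$.
Suppose that $\chi\neq1$.
For $s\in X_j$, the group $Y_j$ acts on $\pi(s)\xi_\chi$ by the character $t\mapsto\chi(st)$.
These characters are distinct, so the vectors $\pi(s)\xi_\chi$ are mutually orthogonal.
Since $X_j=Z_{j-1}$, we get $\|P_{j-1}\xi_\chi\|^2=|K_{j-1}|^{-1}\|\xi_\chi\|^2$.
The projection $P_{j-1}$ preserves the decomposition, so
\[ \|P_{j-1}\xi'\|^2\leq\|P_j\xi'\|^2+|K_{j-1}|^{-1}\|\xi'\|^2. \]
Consequently, for $l<k$ and every $\Lambda_k$-fixed vector $\xi'$,
\begin{equation}\label{chain}
\|P_l\xi'\|^2\leq\|P_k\xi'\|^2+\delta_l\|\xi'\|^2.
\end{equation}

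Taking $\xi'=\xi$, we see that $\|P_k\xi\|^2$ converges and that its limit is at least $\|P_l\xi\|^2-\delta_l$.
Since $Z_k$ commutes with $\Lambda_k$, the vector $P_k\xi$ is $\Lambda_k$-fixed.
So we may also take $\xi'=\xi-P_k\xi$ in (\ref{chain}), which gives $\|P_l(\xi-P_k\xi)\|\leq\delta_l^{1/2}$.
Hence $\langle P_k\xi,P_l\xi\rangle$ is within $\delta_l^{1/2}$ of $\|P_l\xi\|^2$, and
\[ \|P_k\xi-P_l\xi\|^2\leq\|P_k\xi\|^2-\|P_l\xi\|^2+2\delta_l^{1/2}. \]
Thus $(P_k\xi)$ is a Cauchy sequence.
Its limit is fixed by every $\Lambda_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
Suppose that $N=Q*P$.
We deform the free product in the manner of Ioana--Peterson--Popa \cite{IPP}.
On $N[S]=Q*P[S]$, consider the automorphisms $\alpha_t:=\id_Q*\Ad e^{itS}$.
Define representations of $G$ on $L^2(N[S])$ by
\[ \pi_t(g)\xi:=\alpha_t(g)\,\xi\,g^*. \]
The $\Lambda$-fixed vectors are the $Q$-central vectors.
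Since $Q$ is a diffuse abelian free component, they form exactly $L^2(Q)$ \cite{P2}.

Fix $l$ with $\delta_l<1/2$.
The group $Z_l$ is finite, and $\alpha_t\to\id$ pointwise as $t\to0$.
So we can fix $t\neq0$ with $\|P_l1\|_2^2>1/2$.
Lemma \ref{propagate}, applied to the vector $1$, gives a non-zero limit $\xi_\infty=\lim_kP_k1\in L^2(Q)$.
Choose non-trivial elements $z_k\in Z_k$.
Then
\[ \|\pi_t(z_k)\xi_\infty-\xi_\infty\|_2\leq2\|\xi_\infty-P_k1\|_2\longrightarrow0. \]

On the other hand, set $\rho:=|\tau(e^{itS})|^2<1$.
By freeness, $E_N\circ\alpha_t$ multiplies an alternating product of centered elements of $Q$ and $P$ by $\rho^m$, where $m$ is the number of letters from $P$.
So it has norm at most $\rho$ on $L^2(N)\ominus L^2(Q)$.
This space contains $z_k\xi_\infty$, because $z_k\notin\Lambda$ by Lemma \ref{maximal}.
Since $\alpha_t$ fixes $\xi_\infty$, we obtain
\[ |\langle\pi_t(z_k)\xi_\infty,\xi_\infty\rangle|=|\langle E_N\alpha_t(z_k\xi_\infty),\,\xi_\infty z_k\rangle|\leq\rho\|\xi_\infty\|_2^2 \]
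for all $k$.
This is a contradiction.
Hence the maximal amenable MASA $Q$ of $N\cong L(\F_\infty)$ is not freely complemented.
\end{proof}

\end{document}
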